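\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\claim}[1]{\medskip\noindent\underline{Claim #1:}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Stable spiral waves in the Belousov--Zhabotinsky reaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Oregonator model of the Belousov--Zhabotinsky (BZ) reaction in its excitable regime, in a circular dish with a large concentric obstacle and no-flux conditions on both walls. We prove that it has a rigidly rotating spiral wave which is nonlinearly and exponentially stable, with asymptotic phase. The ratio of the two radii is arbitrary, so the spiral can make any number of turns. The same conclusion holds for the three-variable Field--Noyes system, of which Murray's model of BZ fronts is a truncation. No spectral property is assumed. These systems have no comparison principle, the back of their waves passes through a fold, and the spiral meets the outer wall at an angle which is not small. We deal with the last two difficulties by a barrier which is valid behind the front whatever the shape of the back.
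\end{abstract}

\noindent\textbf{Key words.} Belousov--Zhabotinsky reaction, Oregonator, excitable medium, spiral wave, travelling pulse, stability

\noindent\textbf{AMS subject classifications.} 35K57, 35B35, 35B36, 35C07

\section{Introduction}
The Field--Noyes mechanism \cite{FN} for the BZ reaction in a thin unstirred layer leads, after scaling, to the system
\begin{equation}\label{FN}
\begin{array}{l}
u_t=\Delta u+u(1-u)-(u-q)w,\\
w_t=\Delta w+b\,(fz-(u+q)w),\\
z_t=\Delta z+\eps(u-z).
\end{array}
\end{equation}
Here $u,w,z$ measure bromous acid, bromide and oxidised catalyst, $f$ is a stoichiometric factor, $q$ and $\eps$ are small, and $b$ is large. The diffusivities are taken equal, as is usual for an aqueous solution.

Dropping the terms with $q$ and $z$ leaves Murray's model \cite{Mur}, $u_t=\Delta u+u(1-u-w)$, $w_t=\Delta w-buw$. Its bistable fronts were found by Kanel \cite{Ka} and, in the presence of a delay, by Has\'ik, Kopfov\'a, N\'ab\v{e}lkov\'a and Trofimchuk \cite{HKNT}; V-shaped fronts were found in \cite{NWB}. Murray's model is monotone and describes only the leading edge of a BZ wave. It is the catalyst which returns the medium to rest and allows a wave to rotate. The standard model which keeps the catalyst is the limit $b\to\infty$ of \eqref{FN}, the two-variable Oregonator \cite{TF}:
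\begin{equation}\label{Or}
u_t=\Delta u+G(u,z),\qquad z_t=\Delta z+\eps(u-z),\qquad G(u,z)=u(1-u)-fz\,\frac{u-q}{u+q}.
\end{equation}
For $f>1+\sqrt2$ and small $q$ this medium is excitable, see Appendix \ref{ApA}.

Rotating spirals are the best known waves of the reaction. Wiener and Rosenblueth \cite{WR} argued in 1946 that an excitation wave can circulate indefinitely around an obstacle, taking the shape of its involute. Formal asymptotic theories were developed by Keener and Tyson \cite{KT} for \eqref{Or}, and by Bernoff \cite{Be} and others. Existence proofs are classical for $\lambda$--$\omega$ systems \cite{KH} and near a Hopf bifurcation \cite{Sch}. Stability has been proved in scalar models with a comparison principle: by Ogiwara and Nakamura \cite{ON} for a phase equation in an annulus, and by Li and Scheel \cite{LS} for driven curvature flow.

For systems, the general theory of Sandstede and Scheel \cite{SS} derives many properties of spirals, including their persistence and spectra in large discs. It assumes that a spiral and a boundary sink are given, and it does not decide their stability in a particular model. We know of no published proof that a spiral wave of an excitable reaction-diffusion system is stable. Our aim is to give one for the BZ reaction itself.

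Let $\Omega=\{R<|x|<\rho R\}\subset\R^2$, with polar coordinates $(r,\theta)$ and Neumann conditions on $\partial\Omega$. Let $-A_0=-1.0187\ldots$ be the largest zero of the derivative of the Airy function. For a pulse $\Phi$ with rest state $O$, put $\Phi_R=O+\sum_{j\in\mathbb Z}(\Phi(\cdot+2\pi Rj)-O)$.

\begin{theorem}\label{mainT}
For every $f>1+\sqrt2$ there is $q_0>0$ with the following property. Let $0<q<q_0$ and $\rho>1$, and let $\eps>0$ be sufficiently small. Then \eqref{Or} has a travelling pulse $\Phi$ of speed $c>0$ and, for all sufficiently large $R$, a positive solution $U_*(r,\theta-\omega t)$ in $\Omega$ such that:
\begin{itemize}
\item[(i)] $\omega R=c-A_0(2c)^{1/3}R^{-2/3}+O(R^{-1})$.
\item[(ii)] There are $C,\kappa>0$ independent of $R$, and a function $S$ with $|S'(r)-\sqrt{1-R^2/r^2}\,|\le CR^{-1/3}$, for which
\[
|U_*(r,\theta)-\Phi_R(-R\theta-S(r))|\le CR^{-2/3}+Ce^{-\kappa(\rho R-r)}.
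\]
\item[(iii)] There are $C_R,\kappa_R>0$ such that every solution $U$ for which $d=\|U(0)-U_*\|_{C(\overline\Omega)}$ is small enough satisfies, for some $|\theta_0|\le C_Rd$,
\[
\sup_\Omega|U(t,r,\theta)-U_*(r,\theta-\omega t-\theta_0)|\le C_R\,d\,e^{-\kappa_Rt},\qquad t\ge0 .
\]
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Fix the parameters as in Theorem \ref{mainT}. For all sufficiently large $b$, system \eqref{FN} has a rotating wave in $\Omega$ which is stable in the sense of (iii). As $b\to\infty$, its frequency and its components $(u,z)$ converge to $\omega$ and $U_*$.
\end{corollary}

By (ii), the wave has a single arm which follows the involute of the obstacle and makes about $(\sqrt{\rho^2-1}-\arccos\rho^{-1})/2\pi$ turns. The expansion (i) was obtained for curvature flow in \cite{LS}. The principal assertion is (iii). It is local, and we do not estimate the basin of attraction. We do not treat free spirals, unequal diffusivities or delay.

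The proof has two parts. In Section \ref{S2} we construct a planar pulse of \eqref{Or} and a corner wave, which describes the oblique collision of this pulse with a wall, and we prove that both are linearly stable. Solitary waves of a Field--Noyes model were found by Field and Troy \cite{FT}. Stable pulses are known for the FitzHugh--Nagumo system with equal diffusivities \cite{CJ}, and for a cardiac model with a back at a fold \cite{BJSW}. Corners of small angle were constructed for general systems by Haragus and Scheel \cite{HS}. We need every angle. The key is Lemma \ref{barrier}: for small $q$ the front is so fast that no perturbation behind it can keep up with it. Near the front we adapt the super-solution of Ninomiya and Taniguchi \cite{NT}.

In Section \ref{S3} we show, for an arbitrary system with equal diffusivities, that these two waves produce a stable spiral. The ideas of attaching a sink at the outer wall and of using weights which grow outwards come from \cite{SS}. The spectral gap closes as $R\to\infty$, and we obtain the necessary uniform estimates by compactness. Appendix \ref{ApA} collects facts about $G$, Appendix \ref{ApB} follows a wave through the fold, and Appendices \ref{ApC} and \ref{ApD} contain the sub- and super-solutions.

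\section{Pulses and corner waves for the Oregonator}\label{S2}
\subsection{Three properties of an excitable medium}
Consider a general system with smooth $F$,
\begin{equation}\label{RD}
U_t=\Delta U+F(U),\qquad U\in\R^n .
\end{equation}
For $c>0$ and $p\in[0,1)$ put
\[
a=\sqrt{1-p^2},\qquad \xi=ct-px_1+ax_2,\qquad \Pi=\{x\in\R^2:x_1\le0\}.
\]
Functions of $(x_1,\xi)$ are called \emph{travelling}, and solutions defined for all $t\le0$ are called \emph{ancient}. We write $\partial_1$ for the derivative in $x_1$ at fixed $(t,x_2)$. Solutions in $\Pi$ always satisfy $\partial_1U=0$ on $\partial\Pi$, so they extend evenly to $\R^2$. Section \ref{S3} uses only the following properties.
\begin{itemize}
\item (H1) (Rest state) $F(O)=0$, and the eigenvalues of $J=F'(O)$ have negative real parts.
\item (H2) (Pulse) For some $c>0$ there is a nonconstant solution of $\Phi''-c\Phi'+F(\Phi)=0$ with $\Phi(\pm\infty)=O$. Let $L=\partial_\xi^2-c\partial_\xi+F'(\Phi)$. Every bounded solution of $LY=\lambda Y$ with $\Rea\lambda\ge0$ is a multiple of $\Phi'$, and $LY=\Phi'$ has no bounded solution.
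\item (H3) (Corner wave) There is a bounded travelling solution $\cV(x_1,\xi)$ in $\Pi$ which tends to $O$ as $|\xi|\to\infty$, uniformly in $x_1$, and satisfies $|\cV-\Phi(\xi)|\le Ce^{\mu_1x_1}$ for some $\mu_1>0$. If $Y$ is an ancient solution of $Y_t=\Delta Y+F'(\cV)Y$ in $\Pi$ and $|Y|\le Ce^{\mu x_1}$ for some $\mu>0$, then $Y=0$.
\end{itemize}

\begin{theorem}\label{T2}
Let $f>1+\sqrt2$, let $q<q_0(f)$, and let $p\in(0,1)$. For all small $\eps>0$, system \eqref{Or} satisfies (H1)--(H3), and $\Phi$, $\cV$ take values in $[q,1]^2$.
\end{theorem}

We first record some consequences of (H1) and (H2). Put $\|Y\|_\nu=\sup e^{-\nu\xi}|Y(\xi)|$. By (H1) there is $\nu_0>0$ such that, for $\Rea\lambda\ge0$, the equation $\det(\nu^2-c\nu+J-\lambda)=0$ has no root with $-\nu_0\le\Rea\nu\le c$. Hence, for $\nu\in[-\nu_0,c]$, the essential spectrum of $L$ in the norm $\|\cdot\|_\nu$ lies in the open left half-plane, and the generalised eigenfunctions with $\Rea\lambda\ge0$ do not depend on $\nu$. With (H2) this gives (see \cite[Chapter 5]{He})
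\begin{equation}\label{semi}
\|e^{tL}Y-\langle\Psi,Y\rangle\Phi'\|_\nu\le Ce^{-\kappa t}\|Y\|_\nu,\qquad \langle\Psi,Y\rangle:=\int_\R\Psi\cdot Y\,d\xi .
\end{equation}
Here $\Psi$ is the exponentially decaying solution of $L^*\Psi=0$ with $\langle\Psi,\Phi'\rangle=1$. Call a pair $(\nu,\mu)$ \emph{admissible} if $-\nu_0\le\nu-\mu p\le c$ and $0<\mu a^2<pc$.

\begin{lemma}\label{Liou}
Assume (H1), (H2), and let $Y$ be an ancient solution of $Y_t-\Delta Y-F'(\Phi(\xi))Y=\cG$ in $\R^2$.
\begin{itemize}
\item[(a)] If $|Y|\le Ce^{\nu\xi+\mu x_1}$ and $|\cG|\le Ce^{\nu'\xi+\mu'x_1}$ for two admissible pairs, then $|Y|\le C'e^{\nu'\xi+\mu'x_1}$. If moreover $\cG=0$, then $Y=0$.
\item[(b)] If $Y$ is bounded and $\cG=0$, then $Y$ is a constant multiple of $\Phi'(\xi)$.
\end{itemize}
Also, an ancient solution of $Y_t=\Delta Y+JY$ which is bounded by $Ce^{\mu x_1}$, with $\mu\ge0$ small, vanishes.
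\end{lemma}
\begin{proof}
Let $\varsigma=ax_1+px_2$, so that $x_1=a\varsigma-p\xi+pct$. In the variables $(t,\xi,\varsigma)$ the solution operator is $e^{tL}e^{t\partial_\varsigma^2}$. By \eqref{semi}, over a time $t$ it multiplies $\sup|Y|e^{-\nu\xi-\mu x_1}$ by at most $Ce^{-\mu(pc-\mu a^2)t}$. So $Y$ is given by Duhamel's integral from $t=-\infty$, and (a) follows. In case (b), \eqref{semi} gives $Y=\langle\Psi,Y\rangle\Phi'$, and $\langle\Psi,Y\rangle$ is a bounded ancient solution of the heat equation, hence a constant. The last assertion follows from the exponential decay of $e^{tJ}$.
\end{proof}

\subsection{Two lemmas on the region behind the front}
Until the end of Section \ref{S2}, the numbers $f,q,p$ are fixed and $o(1)$ refers to $\eps\to0$. Constants do not depend on $\eps$ unless we say so. We use the notation of Appendix \ref{ApA}. In particular, $O=(u_0,z_0)$ is the rest state, $u_1<u_2$ are the folds of the nullcline $G=0$, and $\varphi$ is the increasing front of $u_t=u_{xx}+G(u,z_0)$, with speed $c_0$ and $\varphi(0)=1/4$. Fix $\ell$ such that $\varphi(-\ell)+e^{-\ell}<u_1$ and $\varphi(\ell)>3/4$.

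To rule out a second excitation, we first solve the penalised system
\begin{equation}\label{pen}
u_t-\Delta u=g(u,z,\xi):=G(u,z)-\chi(\eps\xi/c)\,(u-u_1)_+,\qquad z_t-\Delta z=\eps(u-z).
\end{equation}
The smooth nondecreasing function $\chi:\R\to[0,1]$ is chosen in Appendix \ref{ApB}; it vanishes on a neighbourhood of $(-\infty,0]$. The next lemma is proved in the same appendix.

\begin{lemma}\label{track}
Let $p\in[0,1)$. For $\eps\to0$, let $(u,z)$ be travelling solutions of \eqref{pen} in $\Pi$ with values in $[q,1]^2$ and with $c\to c_0$. Assume that $|z-z_0|\le C\eps e^{\xi}$, and that $u\ge u_2$ on $\{\xi=\ell\}$. Then, for small $\eps$:
\begin{itemize}
\item[(a)] $z\ge z_0-o(1)$ everywhere, and $u\ge u_2-o(1)$ on each fixed strip $\ell\le\xi\le\ell'$;
\item[(b)] $u<u_1$ wherever $\chi>0$, so that $(u,z)$ solves \eqref{Or};
\item[(c)] wherever $\xi\ge\ell$ and $\chi<1$, either $u\ge1/4$ or $fz\ge1/8$;
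\item[(d)] $(u,z)\to O$ as $\xi\to+\infty$, uniformly in $x_1$.
\end{itemize}
\end{lemma}

The difference quotient of $G(\cdot,z)$ between $u$ and $\tilde u$ is
\[
S(u,\tilde u,z)=1-u-\tilde u-\frac{2qfz}{(u+q)(\tilde u+q)}\le1 .
\]
Fix $\vartheta>0$ with $(200(1+f)+4)\,\vartheta e^{200}\le10^{-3}$, and put $h(u)=1-\vartheta e^{200u}$. Since $\vartheta$ depends only on $f$, we can choose $q_0$ so that $c_0>2-\vartheta$ (Appendix \ref{ApA}).

\begin{lemma}\label{barrier}
Let $(u,z)$ solve \eqref{Or} with values in $[q,1]^2$. Let $E>0$ satisfy $E_t-\Delta E\ge(1-2\vartheta)E$ and $|\nabla E|\le2E$. Then
\begin{equation}\label{bar}
(\partial_t-\Delta-S)(h(u)E)\ge\vartheta E
\end{equation}
at each point where $S\le0.98$. The same holds at each point where $fz\ge1/8$ and $S\le S(u,\tilde u,z)$ for some $\tilde u\ge q$. If only $S\le1$, the left side is at least $-E$.
\end{lemma}
\begin{proof}
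We have $h'=-200(1-h)$ and $h''=-200^2(1-h)$. Completing the square,
\[
-h''|\nabla u|^2-2h'\nabla u\cdot\nabla E/E\ge-4(1-h).
\]
Therefore
\[
(\partial_t-\Delta)(hE)\ge E\,[(1-2\vartheta)h-(1-h)(200G+4)]\ge0.99\,hE .
\]
This proves the first and the last assertions. Now let $fz\ge1/8$. If $u\ge1/50$, then $S\le0.98$. If $u\le3q$, then $S\le1-\tilde u-1/(16(\tilde u+q))\le1/2+q$. If $3q\le u\le1/50$, then $G\le1/50-1/16<-1/25$. In this case the bracket is at least $h-2\vartheta+4\vartheta$, and $S\le1$ suffices.
\end{proof}

The two lemmas combine as follows:
\begin{equation}\label{comb}
\begin{minipage}{0.85\textwidth}
For a solution as in Lemma \ref{track}, inequality \eqref{bar} holds in $\{\xi\ge\ell\}$ when $S$ is $G_u(u,z)$, or any difference quotient of $g(\cdot,z,\xi)$ between $u$ and some $\tilde u\ge q$.
\end{minipage}
\end{equation}
Indeed, where $\chi<1$ we use (c), since the penalty only decreases difference quotients. Where $\chi=1$, we have $u<u_1$, and $g(\cdot,z,\xi)$ is decreasing by (a) and \eqref{Gu}.

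\subsection{The pulse}
Since $G_u$ and $G_z$ are negative at $O$, the matrix $J$ has negative trace and positive determinant. Thus (H1) holds.

\claim{1} \emph{For small $\eps$, system \eqref{Or} has a pulse $\Phi=(\phi,\zeta)$ of speed $c=c_0+o(1)$, to which Lemma \ref{track} applies. Moreover,}
\begin{equation}\label{pulse}
|\phi-\varphi|+|\phi'-\varphi'|=o(1)\,e^{\xi},\qquad|\zeta-z_0|+|\zeta'|\le C\eps e^\xi,\qquad|\phi'|\le1+f .
\end{equation}

Fix a small $\kappa>0$. Consider the pairs $(u,c)$ with $|c-c_0|\le\kappa^2$, $u\in C(\R,[q,1])$, $u(0)=1/4$, and $|u-\varphi|\le\kappa e^\xi$ for $\xi\le0$. They form a closed convex set in the topology of locally uniform convergence. Let $z$ be the bounded solution of $z''-cz'+\eps(u-z)=0$. The maximum principle gives $q\le z\le1$ and $|z-z_0|\le C\eps e^\xi$.

For $\xi\le0$ put $\tilde u=\varphi+y$, where $y(0)=0$, $y=O(e^\xi)$ and
\[
y''-cy'+G_u(\varphi,z_0)y=(c-c_0)\varphi'+G(\varphi,z_0)+G_u(\varphi,z_0)(u-\varphi)-G(u,z).
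\]
For $c=c_0$, the homogeneous solutions which decay at $-\infty$ are the multiples of $\varphi'$, and $\varphi'(0)\ne0$. So this problem is uniquely solvable for $c$ near $c_0$, and
\begin{equation}\label{left}
|y|+|y'|\le C\Big(|c-c_0|+\eps+\sup_{\xi\le0}e^{-2\xi}|u-\varphi|^2\Big)e^\xi .
\end{equation}
For $\xi\ge0$, let $\tilde u$ be the bounded solution of $\tilde u''-c\tilde u'-M\tilde u=-Mu-g$ with $\tilde u(0)=1/4$. Here $M$ is so large that $Mu+g$ increases in $u$, which gives $q\le\tilde u\le1$. Finally, put $j=\tilde u'(0+)-\tilde u'(0-)$, and let $\tilde c$ be the point of $[c_0-\kappa^2,c_0+\kappa^2]$ nearest to $c+j$.

For small $\eps$, the map $(u,c)\mapsto(\tilde u,\tilde c)$ is a continuous compact self-map of our set, so it has a fixed point. At a fixed point $(c-c_0)j\ge0$, and $j=0$ if $|c-c_0|<\kappa^2$.

Let $\eps\to0$ along a sequence. The limit solves $u''-cu'+G(u,z_0)=0$ for $\xi\ne0$. For $\xi\le0$ it lies on the increasing branch of the unstable manifold of $u_0$. For $\xi\ge0$ it is bounded, the energy $u'^2/2+\int_{u_0}^uG$ increases, and $\int_{u_0}^{1/4}G>0$. Hence it lies on the increasing branch of the stable manifold of $u_+(z_0)$. At the level $u=1/4$, the slope of the first branch increases strictly with $c$, the slope of the second decreases, and they agree for $c=c_0$; this is the usual phase plane comparison \cite{FM}. So $(c-c_0)j\ge0$ forces $c=c_0$ and $u=\varphi$ in the limit.

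Consequently $j=0$ for small $\eps$, and Lemma \ref{track} applies with $p=0$. The estimates \eqref{pulse} follow from \eqref{left}, from the local convergence to $\varphi$, and from the formulas
\[
\zeta'(\xi)=\eps\int_0^\infty e^{-ct}(\phi-\zeta)(\xi+t)\,dt,\qquad \phi'(\xi)=\int_0^\infty e^{-ct}G(\Phi(\xi+t))\,dt.\tag*{$\square$}
\]

\claim{2} \emph{The pulse satisfies (H2).}

\smallskip
Bounded eigenfunctions with $\Rea\lambda\ge0$ decay exponentially, so the energy estimate gives $|\lambda|\le C$. If $LY=\lambda Y$, then $(L-\lambda)(Y-\beta\Phi')=\lambda\beta\Phi'$ for every $\beta$. It is therefore enough to show, for these $\lambda$, that the problem
\begin{equation}\label{bord}
(L-\lambda)Y=m\Phi',\qquad Y=(Y_1,Y_2)\ \text{bounded},\qquad Y_1(0)=0
\end{equation}
has only the solution $(Y,m)=0$.

Suppose otherwise for a sequence $\eps\to0$. There are no characteristic roots with real part in $[0,c]$, so $\|Y\|_1<\infty$. The maximum principle for $|Y_2|$, with the barrier $e^\xi$, gives $\|Y_2\|_1\le C\eps(\|Y_1\|_1+|m|)$. Normalise $\|Y_1\|_1+|m|=1$. Since $\Rea\lambda\ge0$,
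\[
-|Y_1|''+c|Y_1|'-G_u(\Phi)|Y_1|\le C(|m|+\eps)e^\xi .
\]
The function $h(\phi)e^\xi$ satisfies \eqref{bar} for $\xi\ge\ell$ by \eqref{comb}, and for $\xi\le-\ell$ because $G_u<0$ there. Hence $\|Y_1\|_1\le C(\max_{|\xi|\le\ell}|Y_1|+|m|+\eps)$.

In the limit we obtain a nonzero solution of \eqref{bord} for the scalar front $\varphi$; it is $O(e^\xi)$, and therefore bounded. But for a bistable front, zero is an algebraically simple eigenvalue and there is no other spectrum in $\Rea\lambda\ge0$ \cite[Section 5.4]{He}. So the limit is a multiple of $\varphi'$ with $m=-\lambda Y_1(0)/\varphi'(0)$. It vanishes, a contradiction. \hfill$\square$

\subsection{The corner wave}
Let $p\in(0,1)$ and let $c$ be the speed of the pulse. For a small $\gamma>0$, fixed in Appendix \ref{ApD} independently of $\eps$, put
\begin{equation}\label{E}
\varpi=e^{\gamma x_1},\qquad \xi^+=\xi+\frac{3p}{2\gamma}\,\varpi,\qquad E=\varpi e^{\xi^+}\qquad\text{in }\Pi .
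\end{equation}
Then $E$ is comparable to $e^{\xi+\gamma x_1}$. We have $|\nabla\xi^+|\le1$ and $E_t-\Delta E\ge(c-1-5\gamma)E$, so Lemma \ref{barrier} applies to $E$. On $\partial\Pi$,
\begin{equation}\label{Ebd}
\partial_1E=(p/2+\gamma)E,\qquad\partial_1(h(\phi)E)\ge pE/4 .
\end{equation}

\claim{3} \emph{There is a travelling solution $\cV=(u,z)$ of \eqref{Or} in $\Pi$, to which Lemma \ref{track} applies, with $|u-\phi|\le CE$ and $|z-\zeta|\le C\eps E$.}

\smallskip
In Appendices \ref{ApC} and \ref{ApD} we construct travelling functions $\underline u\le\phi\le\overline u$ with $\overline u-\underline u\le CE$ and with $\underline u\ge u_2$ on $\{\xi=\ell\}$. They satisfy $\partial_1\underline u\le0\le\partial_1\overline u$ on $\partial\Pi$. For small $\eps$ and every $z$ with $|z-\zeta|\le C\eps E$, they also satisfy
\begin{equation}\label{subsup}
\begin{array}{ll}
\underline u_t-\Delta\underline u\le g(\underline u,z,\xi)&\text{where }\underline u\ge q,\\
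\overline u_t-\Delta\overline u\ge g(\overline u,z,\xi)&\text{where }\overline u\le1 .
\end{array}
\end{equation}
Let $u$ be continuous and travelling, with $\max(q,\underline u)\le u\le\min(1,\overline u)$. Let $z$ be the bounded solution of $z_t-\Delta z=\eps(u-z)$ in $\Pi$. The equation for $z-\zeta$ has source $\eps(u-\phi)$ and boundary flux $p\zeta'$, both $O(\eps E)$. So $|z-\zeta|\le C\eps E$ by the maximum principle and \eqref{Ebd}.

Let $\tilde u$ be the bounded solution of $(\partial_t-\Delta+M)\tilde u=Mu+g(u,z,\xi)$ in $\Pi$. By \eqref{subsup}, it lies in the same order interval as $u$. The map $u\mapsto\tilde u$ is continuous and compact for locally uniform convergence. Its fixed point satisfies the assumptions of Lemma \ref{track}. \hfill$\square$

\claim{4} \emph{For fixed $\eps$ there is $\mu_1>0$ such that $|\cV-\Phi|\le Ce^{\mu_1x_1}$.}

\smallskip
Multiply $\cV-\Phi$ by a cutoff function of $x_1$ which vanishes near $0$ and equals $1$ for $x_1\le-1$. Call the product $Y$. By Lemma \ref{track}(d), $\cV$ and $\Phi$ are as close to $O$ as we wish for $\xi\ge\xi_1$. For $\xi\le\xi_1$, Claim 3 gives $Y=O(e^{\gamma x_1})$. Thus
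\[
(\partial_t-\Delta-J)Y=BY+O(e^{-\gamma|x_1|})\quad\text{in }\R\times\R^2,
\]
where the matrix function $B$ is as small as we wish. The operator on the left has a bounded inverse in $L^\infty$, and also in $e^{\mu_1x_1}L^\infty$ for small $\mu_1$. A Neumann series gives the claim. \hfill$\square$

\claim{5} \emph{For small $\eps$, an ancient solution $Y$ of the linearisation at $\cV$ with $|Y|\le Ce^{\mu x_1}$, $\mu>0$, vanishes.}

\smallskip
We may take $Y$ real and $\mu<\min(p,\gamma)$. First, for fixed $\eps$, we improve the bound on $Y$. Write $(\partial_t-\Delta-J)Y=(F'(\cV)-J)Y$. The even extension of the right side is bounded by a multiple of $e^{ct+ax_2}\cosh((p-\mu)x_1)$. Since $a^2+(p-\mu)^2<c$, Duhamel's formula gives $|Y|\le Ce^{\xi+\mu x_1}$.

Next, cut $Y$ off near $\partial\Pi$ as in Claim 4. By Claim 3, the result solves the equation of Lemma \ref{Liou} with $|\cG|\le Ce^{\xi+\gamma x_1}$. Part (a) of that lemma yields $|Y|\le CE$.

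Now suppose that $Y\ne0$ for a sequence $\eps\to0$. The maximum principle gives $\sup|Y_2|/E\le C\eps\sup|Y_1|/E$, and we normalise $\sup|Y_1|/E=1$. Choose $\ell_1\ge\ell$ so that $u\le u_1$ for $\xi\le-\ell_1$. Then $h(u)E$ satisfies \eqref{bar} with $S=G_u(\cV)$ for $|\xi|\ge\ell_1$, and its normal derivative on $\partial\Pi$ is positive. Hence there are points with $|\xi|\le\ell_1$ at which $|Y_1|/E$ stays bounded away from zero.

Translate to these points and pass to the limit. We obtain a nonzero ancient solution of
\[
y_t=\Delta y+G_u(u^\infty,z_0)\,y,\qquad|y|\le Ce^{\xi+\gamma x_1}.
\]
If the points recede from the wall, the domain is $\R^2$ and $u^\infty=\varphi(\xi)$. The proof of Lemma \ref{Liou}(a) applies to the scalar front and excludes this case.

Otherwise $u^\infty$ is a travelling solution of $u_t=\Delta u+G(u,z_0)$ in $\Pi$, with $|u^\infty-\varphi|\le CE$ and with $u^\infty\ge u_2$ for $\xi\ge\ell$. So $u^\infty$ tends to $u_0$ and to $u_+(z_0)$ as $\xi\to-\infty$ and $\xi\to+\infty$, uniformly in $x_1$. Its even extension is a transition front in which one stable state invades the other. Such fronts are increasing in time \cite{BH}, so $u_t^\infty>0$. Since $u^\infty\to\varphi$ as $x_1\to-\infty$, the function $u^\infty_t$ is bounded below by a positive constant on each strip $|\xi|\le\ell_2$.

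Take $\ell_2$ so large that $G_u(u^\infty,z_0)\le-\kappa<0$ outside this strip. Let $K$ be the supremum of $|y|/u_t^\infty$ over the strip. The maximum principle gives $|y|\le Ku_t^\infty$ everywhere; the growth of $y$ is controlled by the super-solution $e^{3\xi^+/2}$. Hence $K>0$. Since $y\to0$ in the strip as $x_1\to-\infty$, the supremum is approached at points with bounded $x_1$. Translating in $t$ and $x_2$, we obtain a limit of $y$ which touches $\pm Ku_t^\infty$. By the strong maximum principle, it equals $\pm Ku^\infty_t$ at all earlier times. This contradicts its decay as $x_1\to-\infty$. \hfill$\square$

\medskip
Claims 1--5 prove Theorem \ref{T2}.

\section{Proof of the main result}\label{S3}
Theorem \ref{mainT} follows from Theorem \ref{T2} and the next statement. The wave constructed below is uniformly close to values of $\Phi$ and $\cV$, so for \eqref{Or} it is positive.

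\begin{theorem}\label{T3}
Let $\rho>1$. Suppose that \eqref{RD} satisfies (H1), (H2), and (H3) with $p=p_*:=\sqrt{1-\rho^{-2}}$. Then for all large $R$ it has a rotating wave in $\Omega$ with properties (i)--(iii).
\end{theorem}

In this section $O=0$, $\delta=R^{-1/3}$, and $o(1)$ refers to $R\to\infty$. Constants do not depend on $R$.

\subsection{A solution attached to the obstacle}
Put $y=r-R$, $N=(\rho-1)R$, $a=R/r$ and $v=\omega R$. Given a function $p(y)$, we look for $U=\cU(y,\xi)$, where
\[
\xi=R(\omega t-\theta)-\int_0^yp\ \in\ \R/2\pi R\mathbb Z .
\]
The radial derivative becomes $X_p=\partial_y-p\,\partial_\xi$. The problem for a rotating wave is
\begin{equation}\label{rot}
\mathcal F(\cU,p,v):=X_p^2\cU+r^{-1}X_p\cU+a^2\cU_{\xi\xi}-v\,\cU_\xi+F(\cU)=0,
\end{equation}
with $X_p\cU=0$ at $y=0$ and at $y=N$. This equation is uniformly elliptic. In this subsection we ignore the condition at $y=N$.

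Let $\beta=A_0(2c)^{1/3}$ and $\varkappa=(c^2/2)^{1/3}$. The function
\[
P(\tau)=-\frac{2\varkappa}{c}\,\frac{\mathrm{Ai}'(\varkappa\tau-A_0)}{\mathrm{Ai}(\varkappa\tau-A_0)}
\qquad\text{solves}\qquad P^2-2\tau=\frac2c(P'-\beta),\quad P(0)=0 .
\]
It is positive for $\tau>0$, with $P'(0)>0$, $P\sim\sqrt{2\tau}$ at infinity, and $|P^{(j)}|\le C(1+\tau)^{1/2-j}$. Put
\[
\tau=\frac{1-a^2}{2\delta^2},\qquad p_0=\delta P(\tau),\qquad Q=\delta^2P'(\tau),\qquad v_0=c-\beta\delta^2 .
\]
Since $d\tau/dy=\delta a^3$ and $1-a^3\le3\delta^2\tau$, we have
\[
p_0^2+a^2-1=\tfrac2c(Q-\beta\delta^2),\qquad p_0'=Q+O(\delta^3),\qquad Q'=O(\delta^3).
\]
The function $B=\xi\Phi'/c$ satisfies $LB=\frac2c\Phi''-\Phi'$. In particular, $\langle\Psi,\Phi''\rangle=c/2$. Let $B_R$ be its periodisation, and put
\[
\cU_0=\Phi_R+\big(\beta\delta^2-Q-Q'(0)e^{-y}\big)B_R,\qquad\text{so that}\quad\partial_y\cU_0(0,\cdot)=0 .
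\]
Periodisation causes only exponentially small errors. The terms of order $\delta^2$ in $\mathcal F(\cU_0,p_0,v_0)$ are
\[
(Q-\beta\delta^2)(\tfrac2c\Phi''-\Phi')+(\beta\delta^2-Q)LB=0 .
\]
Writing $|\cdot|_j$ for the norm of $C^{j,1/2}$, we obtain $|\mathcal F(\cU_0,p_0,v_0)|_0\le C\delta^3$ on $0\le y\le N+2$.

To correct $\cU_0$ we work on the doubled interval $I=[0,N']$, $N'=2N+6$. Extend $r(y)$ from $[0,N+2]$ to a smooth function on $I$, symmetric about the midpoint, with derivatives bounded independently of $R$. Define $a$ and $p_0$ on $I$ by the same formulas. Then
\begin{equation}\label{coef}
\begin{array}{c}
p_0|_{\partial I}=0,\qquad p_0\ge\delta/C\ \text{ at distance at least }1/\delta\text{ from }\partial I,\\[2pt]
|p_0'|+|p_0''|+|p_0^2+a^2-1|\le C\delta^2 .
\end{array}
\end{equation}
Consider the triples $(V,k,\sigma)$, where $V(y,\xi)$ satisfies $\langle\Psi,V(y,\cdot)\rangle=0$ for all $y$, both $V_y$ and $k(y)$ vanish on $\partial I$, and $\sigma\in\R$. Define
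\begin{gather*}
\mathcal L(V,k,\sigma)=X_{p_0}^2V+a^2V_{\xi\xi}-cV_\xi+F'(\Phi_R)V-(k'+\sigma)\Phi_R'+2p_0k\,\Phi_R'',\\
\mathfrak n=|V|_2+|k'|_0+\sup(p_0+\delta)|k|+|\sigma| .
\end{gather*}

\begin{lemma}\label{LA}
For large $R$, the operator $\mathcal L$ is an isomorphism onto $C^{0,1/2}$, and $\mathfrak n\le C|\mathcal L(V,k,\sigma)|_0$.
\end{lemma}
\begin{proof}
Let $\cG=\mathcal L(V,k,\sigma)$. Pair this equation with $\Psi$, and use $\langle\Psi,V_{yy}\rangle=\langle\Psi,LV\rangle=0$:
\begin{equation}\label{proj}
k'-cp_0k+\sigma=2p_0\langle\Psi',V_y\rangle-\langle\Psi,\cG\rangle+O(\delta^2\mathfrak n).
\end{equation}
This identity, Schauder estimates and interpolation give
\[
\mathfrak n\le C\big(\sup|V|+\sup(p_0+\delta)|k|+|\sigma|+|\cG|_0\big).
\]
Suppose that $\mathfrak n=1$ and $|\cG|_0\to0$ along a sequence $R\to\infty$. We show that the other three terms tend to zero.

We first prove that $p_0\langle\Psi',V_y\rangle\to0$ uniformly. This is clear at points where $p_0\to0$. At points where $p_0\to p>0$, translate in $y$ and pass to the limit. The limit $k$ is bounded. If $\eta'=k$, then
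\[
\cA_p(V-\eta\Phi')=\sigma\Phi',\qquad\cA_p:=(\partial_y-p\partial_\xi)^2+(1-p^2)\partial_\xi^2-c\partial_\xi+F'(\Phi).
\]
Note that a solution of $\cA_pY=\lambda Y$ gives the ancient solution $e^{\lambda t}Y(x_1,\xi)$ of the equation in Lemma \ref{Liou}. The difference of two $y$-translates of $V-\eta\Phi'$ is a bounded solution of $\cA_pY=0$, hence a multiple of $\Phi'$. Since $\langle\Psi,V\rangle=0$, the limit $V$ does not depend on $y$, as required.

Now \eqref{proj} and $k(N')=0$ give
\[
k(y)=\int_y^{N'}\exp\Big(-c\int_y^tp_0\Big)(\sigma+o(1))\,dt .
\]
From $k(0)=0$ we get $\sigma\to0$. By \eqref{coef}, $p_0(y)\le p_0(t)+C\delta^2(t-y)$ and $\int_y^tp_0\ge\delta(t-y)/C-C$. Consequently
\[
(p_0(y)+\delta)\int_y^{N'}\exp\Big(-c\int_y^tp_0\Big)dt\le C .
\]
So $(p_0+\delta)k\to0$ uniformly, and then $k'\to0$ by \eqref{proj}.

Finally, translate to points where $|V|$ is maximal. If they remain near $\partial I$, then $p=0$ in the limit, and we reflect evenly. If their $\xi$-coordinates stay bounded, the limit is a bounded solution of $\cA_pV=0$ with $\langle\Psi,V\rangle=0$. Otherwise it solves the same equation with $J$ in place of $F'(\Phi)$. In both cases it vanishes by Lemma \ref{Liou}. This proves the estimate.

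For surjectivity, substitute $Y=V-\eta\Phi_R'$ with $\eta=\int_0^yk$. Then $Y$ ranges over the functions which satisfy the Neumann conditions and the single constraint $\langle\Psi,Y(0,\cdot)\rangle=0$. Moreover, $\mathcal L$ equals $(X_{p_0}^2+a^2\partial_\xi^2)Y$ plus compact terms. With the additional unknown $\sigma$, its index is zero.
\end{proof}

Use the identity $X_{p_0+k}^2=X_{p_0}^2-k'\partial_\xi-2k\partial_y\partial_\xi+(2p_0k+k^2)\partial_\xi^2$ to write
\[
\mathcal F(\cU_0+V,p_0+k,v_0+\sigma)=\mathcal F(\cU_0,p_0,v_0)+\mathcal L(V,k,\sigma)+\mathcal N(V,k,\sigma),\qquad\mathcal N(0)=0 .
\]
On a ball $\mathfrak n\le K\delta^3$, the map $\mathcal N$ has Lipschitz constant $O(\delta)$. Indeed, $|k|_0\le C\mathfrak n/\delta$, so the term $k^2\cU_{\xi\xi}$ contributes $O(\delta)$. All other terms contribute $O(\delta^2)$, because $\cU_0-\Phi_R=O(\delta^2)$, $\partial_y\cU_0=O(\delta^3)$, $r^{-1}=O(\delta^3)$ and $v_0-c=O(\delta^2)$.

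Multiply $\mathcal F(\cU_0,p_0,v_0)+\mathcal N$ by a cutoff function which equals $1$ for $y\le N+1$ and $0$ for $y\ge N+2$, and apply the contraction principle. We obtain a solution $(\cU,p,v)$ of \eqref{rot} on $0\le y\le N+1$, with $p(0)=0$, $\cU_y(0,\cdot)=0$ and
\begin{equation}\label{base}
\begin{array}{c}
v=v_0+O(\delta^3),\qquad p=p_0+O(\delta^2),\qquad p\ge0,\qquad|p'|\le C\delta^2,\\[2pt]
|\cU-\Phi_R|_2\le C\delta^2,\qquad X_p\cU_\xi=-p\,\Phi_R''+O(\delta^2(p+\delta)).
\end{array}
\end{equation}
From now on $p(y)$ is this function, and $X=X_p$.

\subsection{A weighted estimate}
Fix a small $\mu>0$, with $4\mu<\min(\mu_1,c,\nu_0)$ and such that the last assertion of Lemma \ref{Liou} holds for rates up to $\mu$. Put
\[
W(y)=\exp\Big(-\mu\int_y^Np\Big),\qquad m_0=p+\delta .
\]
Since $p$ is bounded away from zero for $y\ge N/4$, we have
\begin{equation}\label{W}
W\le Ce^{-\kappa(N-y)},\qquad W\le Cm_0^4 .
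\end{equation}

We now attach the corner wave. Add to $\cU$ the function $(\cV-\Phi)(y-N,\xi)$, cut off smoothly outside the set $\{N-y\le l,\ |\xi|\le l\}$, where $l\to\infty$ sufficiently slowly as $R\to\infty$. The $X$-derivative of the sum at $y=N$ is a function $\mathsf b(\xi)$ which tends to zero with all its derivatives. Subtract $(y-N)\mathsf b(\xi)$, cut off at distance $1$ from $y=N$, and call the result $\cU^a$. It satisfies both boundary conditions, equals $\cU$ for $y\le3N/4$, and
\begin{equation}\label{res}
\sup|\mathcal F(\cU^a,p,v)|/W\to0 .
\end{equation}
Indeed, on bounded neighbourhoods of $(N,0)$ we have $\cU^a\to\cV$, $p\to p_*$, $a\to1/\rho$ and $v\to c$. Where the cutoff acts, $\cV-\Phi$ and its derivatives are $o(W)$ by (H3).

Let $\cA=X^2+r^{-1}X+a^2\partial_\xi^2-v\partial_\xi+F'(\cU^a)$, with the conditions $XY=0$ at $y=0$ and $y=N$.

\begin{lemma}\label{LB}
Fix $\Lambda>0$. Let $R$ be large, $\Rea\lambda\ge0$ and $|\lambda|\le\Lambda$. If $(\cA-\lambda)Y-\sigma\,\cU^a_\xi=\cG$ and $\langle\Psi,Y(0,\cdot)\rangle=0$, then
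\begin{equation}\label{west}
\|(Y,\sigma)\|_*:=\sup\frac{m_0^2\,(|Y|+|\nabla Y|)}{W}+\frac{|\sigma|}{W(0)}\le C\sup\frac{|\cG|}{W}.
\end{equation}
\end{lemma}
\begin{proof}
For $y\le N/2$ write $Y=\eta(y)\,\cU_\xi+V$ with $\langle\Psi,V\rangle=0$. Then $\eta(0)=\eta'(0)=0$ and $XV(0,\cdot)=0$. Since $\cA\,\cU_\xi=0$ in this region,
\begin{equation}\label{Veq}
(\cA-\lambda)V=\cG+(\sigma+\lambda\eta-\eta''-r^{-1}\eta')\,\cU_\xi-2\eta'X\cU_\xi .
\end{equation}
Put $m=m_0+|\lambda|^{1/2}$. By local elliptic estimates, it is enough to bound
\[
\frac{|\sigma|}{W(0)}+\sup\frac{m^2|Y|}{W}+\sup_{y\le N/2}\frac{|V|+|\eta''|+m|\eta'|}{W}.
\]
Suppose that this quantity equals $1$, while $\cG=o(W)$, along a sequence $R\to\infty$. By \eqref{base}, the right side of \eqref{Veq} is $O(W)$, and hence $\nabla V=O(W)$.

\emph{Step 1: points $y_R$ at which $p$ stays away from zero.} Here $W(0)/W(y_R)\to0$, so the term with $\sigma$ disappears in the limit. Translates of $Y/W(y_R)$ converge to a solution of a homogeneous equation, bounded by $Ce^{\mu py}$.

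If $N-y_R\to\infty$, this equation is $\cA_pY=\lambda Y$, or the same equation with the potential $J$. The limit vanishes by Lemma \ref{Liou}. If $N-y_R$ is bounded, the limit yields an ancient solution in $\Pi$ with the potential $F'(\cV)$ or $J$. It vanishes by (H3), or by Lemma \ref{Liou} after reflection. Thus $Y$ and $\nabla Y$ are $o(W)$ at such points, uniformly in $\xi$. The same then holds for $\eta,\eta',V,\nabla V$ if $y_R\le N/2$.

\emph{Step 2: the equation for $\eta$.} By Step 1, $p\langle\Psi',V_y\rangle=o(W)$ uniformly for $y\le N/2$. Pair \eqref{Veq} with $\Psi$ as in \eqref{proj}, and use \eqref{base} and $\langle\Psi,\Phi''\rangle=c/2$. This gives
\begin{equation}\label{eta}
\eta''-cp\,\eta'-\lambda\eta=\sigma+o(W),\qquad\eta(0)=\eta'(0)=0 .
\end{equation}

\emph{Step 3: $\sigma=o(W(0))$ and $m^2|\eta|+m|\eta'|=o(W)$.} It remains to consider points $y_R$ with $p(y_R)\to0$. Put $m_R=m(y_R)$.

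Suppose first that $m_R/\delta$ is bounded. Then $\delta y_R$ and $\lambda/\delta^2$ are bounded. The functions $\delta^2\eta(t/\delta)/W(0)$ converge to a solution of
\[
\tilde\eta''-cP(t)\tilde\eta'=\tilde\lambda\tilde\eta+\tilde\sigma,\qquad\tilde\eta(0)=\tilde\eta'(0)=0,\qquad|\tilde\eta|+|\tilde\eta'|\le C\exp\Big(\mu\int_0^tP\Big),
\]
where $\Rea\tilde\lambda\ge0$ and $\tilde\sigma=\lim\sigma/W(0)$. Let $M=\exp(-c\int_0^tP)$. Since $2\mu<c$, we may integrate by parts:
\[
\int_0^\infty M|\tilde\lambda\tilde\eta+\tilde\sigma|^2dt=-\overline{\tilde\lambda}\int_0^\infty M|\tilde\eta'|^2dt .
\]
Taking real parts shows that $\tilde\lambda\tilde\eta+\tilde\sigma=0$. Hence $\tilde\eta=0$ and $\tilde\sigma=0$.

Suppose next that $m_R/\delta\to\infty$. Since $|p'|\le C\delta^2$, the functions $m_R^2\eta(y_R+t/m_R)/W(y_R)$ converge to a solution of an equation with constant coefficients,
\[
\tilde\eta''-c\tilde p\,\tilde\eta'-\tilde\lambda\tilde\eta=\tilde\sigma,\qquad\tilde p+|\tilde\lambda|^{1/2}=1,\qquad|\tilde\eta|\le Ce^{\mu\tilde pt}.
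\]
If $m_Ry_R$ is bounded, the domain is a half-line, $\tilde p=0$, and $\tilde\eta$ has zero Cauchy data at the endpoint. Boundedness of $\tilde\eta$ then forces $\tilde\sigma=0$ and $\tilde\eta=0$.

Applying the cases treated so far with $y_R=0$, we get $\sigma=o(W(0))$. In the remaining case, therefore, the domain is $\R$ and $\tilde\sigma=0$. If $\Rea\nu=\mu\tilde p$, then $\Rea(\nu^2-c\tilde p\nu)\le0$, with equality only for $\tilde p=\nu=0$. So no characteristic root has real part $\mu\tilde p$, and again $\tilde\eta=0$.

\emph{Step 4.} Now \eqref{eta} gives $\eta''=o(W)$, so the right side of \eqref{Veq} is $o(W)$. At points where $p\to0$, the limit of $V/W(y_R)$, reflected if necessary, is bounded. It either solves $\cA_0V=\lambda V$ with $\langle\Psi,V\rangle=0$, or solves the equation with the potential $J$. It vanishes by Lemma \ref{Liou}. Thus every term of the normalised quantity tends to zero, a contradiction.
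\end{proof}

\subsection{Proof of Theorem \ref{T3}}
We look for a solution of $\mathcal F(\cU^a+Y,p,v+\sigma)=0$ with $\langle\Psi,Y(0,\cdot)\rangle=0$. This equation reads
\[
\cA Y-\sigma\,\cU^a_\xi=-\mathcal F(\cU^a,p,v)+\sigma Y_\xi+O(|Y|^2).
\]
The operator on the left has index zero, so it is invertible by Lemma \ref{LB}. By \eqref{W}, the last two terms are bounded by $C\|(Y,\sigma)\|_*^2W$, with the corresponding Lipschitz estimate. In view of \eqref{res}, the contraction principle gives a solution with $\|(Y^\sharp,\sigma^\sharp)\|_*=o(1)$.

Put $\cU^\sharp=\cU^a+Y^\sharp$ and $\omega=(v+\sigma^\sharp)/R$. This is a rotating wave in $\Omega$, smooth by elliptic regularity. The number $\sigma^\sharp$ is exponentially small in $R$, and $|\cU^\sharp-\cU|\le CW^{1/2}$. So (i) and (ii) follow from \eqref{base}, with $S(r)=\int_0^{r-R}p$.

The linearisation in the rotating frame is
\[
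\cA^\sharp=\cA-\sigma^\sharp\partial_\xi+F'(\cU^\sharp)-F'(\cU^a),
\]
and $\cA^\sharp\cU^\sharp_\xi=0$. In the original variables it equals $\Delta+\omega\partial_\theta+F'(U_*)$, with $|\omega x|\le C$. The energy estimate therefore confines its eigenvalues with $\Rea\lambda\ge0$ to a disc $|\lambda|\le\Lambda$ independent of $R$. By \eqref{W},
\[
|(\cA^\sharp-\cA)Y|+|\sigma Y^\sharp_\xi|\le o(1)\,\|(Y,\sigma)\|_*W .
\]
Hence \eqref{west} remains true with $(\cA^\sharp,\cU^\sharp_\xi)$ in place of $(\cA,\cU^a_\xi)$.

Let $\cA^\sharp Y=\lambda Y$ with $\Rea\lambda\ge0$. Write $Y=\alpha\,\cU^\sharp_\xi+\widetilde Y$ with $\langle\Psi,\widetilde Y(0,\cdot)\rangle=0$. Then $(\cA^\sharp-\lambda)\widetilde Y=\lambda\alpha\,\cU^\sharp_\xi$, so $\widetilde Y=0$ and $\lambda\alpha=0$. In the same way, $\cA^\sharp Y=\cU_\xi^\sharp$ has no solution.

Thus zero is an algebraically simple eigenvalue, and there is no other eigenvalue in $\Rea\lambda\ge0$. The operator $\cA^\sharp$ is sectorial in $C(\overline\Omega)$ and has compact resolvent, so the rest of its spectrum lies in a half-plane $\Rea\lambda\le-\kappa<0$, with $\kappa$ depending on $R$. The rotations of $U_*$ form a circle of equilibria in the rotating frame. Property (iii) is now the principle of linearised stability with asymptotic phase \cite[Section 5.1]{He}. \hfill$\square$

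\subsection{Proof of Corollary \ref{cor}}
Here $R$ is fixed, and $\mathcal D=\Delta+\omega\partial_\theta$ with Neumann conditions. For $(u,z,\omega)$ near the wave in $C^1(\overline\Omega)^2\times\R$, let $T_b$ be the inverse of $u+q-b^{-1}\mathcal D$. By the maximum principle, the operators $T_b$ are uniformly bounded in $C(\overline\Omega)$. Moreover, $T_b\cG\to\cG/(u+q)$ as $b\to\infty$, uniformly for $\cG$ and $u$ in compact subsets of $C(\overline\Omega)$. This is clear when the quotient is smooth and satisfies the boundary condition, and it follows in general by density.

For rotating waves, the second equation of \eqref{FN} reads $w=T_b(fz)$. The derivative of $w$ with respect to $(u,z)$ is $T_b(f\dot z-w\dot u)$. Its derivative with respect to $\omega$ is $b^{-1}T_bw_\theta$, where $w_\theta=T_b(fz_\theta-wu_\theta)$. Hence the remaining two equations, written as a fixed point problem in $C^1$, converge together with their derivatives to those of \eqref{Or}. Since zero is a simple eigenvalue, the implicit function theorem gives the wave and its frequency.

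For an eigenfunction $(\dot u,\dot w,\dot z)$ with $\Rea\lambda\ge0$, the maximum principle gives $\sup|\dot w|\le C\sup(|\dot u|+|\dot z|)$. So $|\lambda|\le C$ uniformly in $b$, by the resolvent estimate for the other two equations. If the spectral conclusion of the previous subsection failed along a sequence $b\to\infty$, we would pass to the limit in the problem with the additional unknown $\sigma$. This would give a nonzero solution of $(\cA^\sharp-\lambda)Y=\sigma\,\cU^\sharp_\xi$ with $\langle\Psi,Y(0,\cdot)\rangle=0$, contrary to \eqref{west}. Stability follows as before. \hfill$\square$

\appendix
\section{Excitable character of system \eqref{Or}}\label{ApA}
For $u>q$ write
\[
G=\frac{u-q}{u+q}\,(H(u)-fz),\qquad H(u)=u(1-u)\frac{u+q}{u-q}.
\]
The sign of $H'$ is that of $-2u^3+(1+2q)u^2-2q(1-q)u-q^2$. So, for small $q$, the function $H$ has exactly two critical points in $(q,1)$, both nondegenerate. They are a minimum $u_1\sim(1+\sqrt2)q$ and a maximum $u_2<1/2$, with $u_2\to1/2$ as $q\to0$.

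Since $H(u)/u$ is decreasing, there is a unique equilibrium $u_0=z_0$ in $(q,1)$, and $u_0\sim q(f+1)/(f-1)$. The condition $f>1+\sqrt2$ gives $u_0<u_1$. Put $z_*=H(u_2)/f$, so that $fz_*\to1/4$ as $q\to0$.

For $z\le z_*$, the largest zero of $G(\cdot,z)$ is $u_+(z)\ge u_2$. For $z\ge z_0-o(1)$, the smallest zero is $u_-(z)<u_1$, and $u_-(z_0)=u_0$. Both decrease with $z$, and $u_-$ is the only zero when $z>z_*$. For $z<z_0$ we have $G>0$ on $[q,u_0]$. Also $G_{uu}>0$ for $u\le u_1$, $G_{uz}<0$, and $G_u(u_1,z_0)<0$. Thus
\begin{equation}\label{Gu}
G_u<1\ \text{ always},\qquad G_u<0\ \text{ if }u\ge1/2,\ \text{ or if }u\le u_1\text{ and }z\ge z_0-o(1).
\end{equation}
Next, for small $q$,
\begin{equation}\label{KPP}
-G(u,z)\le\tfrac45(u_2-u)\qquad\text{for }q\le u\le u_2,\ z\le z_* .
\end{equation}
Indeed, $-G\le(H(u_2)-H(u))_+$. For $u\le1/8$ we use $H(u_2)\to1/4<\frac45\cdot\frac38$. For $u\ge1/8$ we use $\max H'\to3/4$.

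The function $G(\cdot,z_0)$ is bistable. So there is an increasing front $\varphi$ from $u_0$ to $u_+(z_0)$, with $\varphi''-c_0\varphi'+G(\varphi,z_0)=0$ and a unique speed $c_0$ \cite{FM}. It satisfies $|\varphi''|\le C\varphi'$ and $\varphi'\le Ce^{c_0\xi}$, and $\varphi'$ decays exponentially at $+\infty$.

As $q\to0$, $G(u,z_0)-u(1-u)\to0$ uniformly on $[q,1]$. Hence $c_0>0$ and $\int_{u_0}^{1/4}G(u,z_0)\,du>0$ for small $q$. Moreover, $\liminf_{q\to0}c_0\ge2$. Otherwise the profiles would converge to a monotone front of the KPP--Fisher equation with speed less than $2$.

\section{Analysis of the passage through the fold}\label{ApB}
We prove Lemma \ref{track}. Extend the solutions evenly to $\R^2$. Bounded entire solutions of the heat equation are constant. So every sequence of translates, with $\eps\to0$, has a \emph{local limit} in which $z$ and $\chi$ are constants and $u$ is an entire solution of
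\begin{equation}\label{lim}
u_t=\Delta u+G(u,z)-\chi\,(u-u_1)_+ .
\end{equation}
By comparison with the ordinary differential equation, $u$ lies between the smallest and the largest zero of the nonlinearity. Near an infimum of $z$, the second equation of \eqref{pen} gives $u\le z+o(1)$. If $z<z_0$ in the local limit, then $u>u_0>z$, which is impossible. So $z\ge z_0-o(1)$.

\smallskip
\emph{Choice of $\chi$.} There are $\kappa>0$ and $\tau_0\ge1$, with $f(z_*-4\kappa)\ge1/8$, such that for small $\eps$
\begin{equation}\label{hair}
\begin{array}{c}
u(t,x)\le1/4,\quad z(t,x)\ge z_*-4\kappa\\[2pt]
\Longrightarrow\quad u(t+\tau,x')<u_1\ \text{ for }\tau\in[\tau_0,2\tau_0],\ |x'-x|\le1 .
\end{array}
\end{equation}
To see this, consider an entire solution of \eqref{lim} with $z\ge z_*$, $\chi\in[0,1]$ and $u(0,0)\le1/4$. It satisfies $u(0,x)\le\min(u_2,1/4+C|x|)$, and it is a sub-solution of $u_t=\Delta u+G(u,z_*)$. The function $-G(\cdot,z_*)$ is positive on $(u_-(z_*),u_2)$ and vanishes exactly to second order at $u_2$. In dimension two, the hair-trigger theorem \cite[Theorem 3.1]{AW} then says that every solution with values in this closed interval, other than $u_2$, converges locally uniformly to $u_-(z_*)$. This fixes $\tau_0$, and \eqref{hair} follows by compactness.

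Let $\mathsf z'=u_+(\mathsf z)-\mathsf z$, $\mathsf z(0)=z_0$, and let $s_*<\infty$ be the time at which $\mathsf z=z_*$. We take $\chi=0$ on $(-\infty,s_*+\kappa]$ and $\chi=1$ on $[s_*+2\kappa,\infty)$.

\smallskip
\emph{A slow variable.} Put
\[
\hat\xi=ct+ax_2+p\sqrt{x_1^2+1/\eps},\qquad s=\eps\hat\xi/c .
\]
Then $0\le\hat\xi-\xi\le\eps^{-1/2}$, $|\nabla\hat\xi|\le1$ and $|\Delta\hat\xi|\le\sqrt\eps$. Hence $(\partial_t-\Delta)Z(s)=\eps Z'(s)+o(\eps)$ for smooth $Z$. Also, $e^{\hat\xi}$ is a super-solution of $\partial_t-\Delta-4/5$.

Suppose that $u\le\mathsf g(z)+o(1)$ on a strip $s_1\le s\le s_2$, where $\mathsf g$ is nonincreasing. Let $Z'=\mathsf g(Z)-Z$, and suppose that $z\le Z(s_1)+o(1)$ on $\{s=s_1\}$. Then $z\le Z(s)+o(1)$ for $s$ in compact subsets of $[s_1,s_2)$. This follows by comparison with $Z_\alpha(s)+e^{\hat\xi-cs_2/\eps}$, where $Z_\alpha'=\mathsf g(Z_\alpha)-Z_\alpha+\alpha$, $Z_\alpha(s_1)=Z(s_1)+\alpha$, and $\alpha>0$ is arbitrary. The analogous lower bound also holds. We refer to this as \emph{slow comparison}.

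\smallskip
\emph{The plateau.} Local limits give $u\le u_+(\min(z,z_*))+o(1)$. Slow comparison then gives $z\le\mathsf z(s)+o(1)$ for $0\le s<s_*$.

Let $s_2<s_*$. By \eqref{KPP}, $(u_2-u)_+$ is a sub-solution of $\partial_t-\Delta-4/5$ on $\{\xi\ge\ell,\ s\le s_2\}$, and it vanishes at $\xi=\ell$. So it is at most $e^{\hat\xi-cs_2/\eps}$. This proves (a). It also shows that local limits with $0<s<s_*$ satisfy $u\ge u_2$, and hence $u=u_+(z)$.

By slow comparison, $z=\mathsf z(s)+o(1)$ for $0\le s<s_*$. Using $\mathsf g=0$ to cross $s_*$, we obtain $z\ge z_*-o(1)$ where $s=s_*+o(1)$, and $z\ge z_*-4\kappa$ for $s_*-\kappa\le s\le s_*+3\kappa$. This proves (c).

\smallskip
\emph{The fall.} Suppose that $u\ge u_1$ at a point $(t,x)$ where $T:=s-s_*\in[\kappa/2,3\kappa]$. Consider the cone
\[
\tau_0\le t-t'\le T/\eps,\qquad|x'-x|\le(t-t')/(2\tau_0).
\]
The segments joining its points to $(t,x)$ lie in the strip $s_*-\kappa\le s\le s_*+3\kappa$. Iterating \eqref{hair} along them shows that $u>1/4$ in the cone.

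Apply Duhamel's formula to $z$, starting at time $t-T/\eps$. The heat kernel spreads only over distances of order $\sqrt{t-t'}$, so
\[
z(t,x)\ge e^{-T}z_*+(1-e^{-T})/4-o(1).
\]
Since $z_*<1/4$, the local limit at $(t,x)$ has $z>z_*$. Thus $u=u_-(z)<u_1$ in this limit, a contradiction.

For $s\ge s_*+3\kappa$ we have $\chi=1$, and $u_-(z)$ is the only zero of the nonlinearity in \eqref{lim}. So $u=u_-(z)+o(1)<u_1$ there. This proves (b).

\smallskip
\emph{The return to rest.} Fix a small $\eps$, and take any limit of translates along which $\xi\to+\infty$. It is an entire solution of \eqref{Or} with $u=u_-(z)+o(1)$. The maximum principle for $z$ shows that it lies within $o(1)$ of $O$.

Suppose that it differs from $O$ for a sequence $\eps\to0$. Let $(Y_1,Y_2)$ be its difference from $O$, normalised to have supremum norm $1$. In every local limit, $Y_2$ is constant and $(\partial_t-\Delta)Y_1=G_u(O)Y_1+G_z(O)Y_2$. So $Y_1+\alpha Y_2\to0$ uniformly, where $\alpha=G_z(O)/G_u(O)>0$. But then $(\partial_t-\Delta+\eps(1+\alpha))Y_2=o(\eps)$, and both components tend to zero. This contradiction proves (d). \hfill$\square$

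\section{Construction of a sub-solution}\label{ApC}
In this appendix and the next, $h=h(\phi(\xi))$ and $o(E)$ means $o(1)E$. Replacing $z$ by $\zeta$ in $g$ costs only $o(E)$. The number $\gamma$ is the one fixed in Appendix \ref{ApD}; it is small enough that $\gamma<pc/4$ and $\varphi'(\xi)e^{\gamma\xi}\to0$ as $\xi\to+\infty$.

The function $y_0=\varphi'(\xi)e^{\gamma(x_1+p\xi)}$ satisfies
\[
(\partial_t-\Delta-G_u(\varphi,z_0))y_0=\big(\gamma(pc-\gamma a^2)+o(1)\big)y_0\ge\tfrac12\gamma pc\,y_0 .
\]
The ratio $y_0/E$ is bounded, is bounded away from zero for $|\xi|\le\ell$, and tends to zero as $|\xi|\to\infty$. By Lemma \ref{barrier}, $(\partial_t-\Delta-G_u(\varphi,z_0))(hE)$ is at least $-E$ everywhere, and at least $\vartheta E$ for $|\xi|\ge\ell$. So, for small $\kappa_2>0$, the function $\mathcal Y=y_0+\kappa_2hE$ satisfies
\[
(\partial_t-\Delta-G_u(\varphi,z_0))\mathcal Y\ge\kappa_2\vartheta E .
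\]
Put $\underline u=\phi-\kappa_3\mathcal Y$. Where $\underline u\ge q$, let $S$ be the difference quotient of $g(\cdot,\zeta,\xi)$ between $\phi$ and $\underline u$. Then
\[
\underline u_t-\Delta\underline u-g(\underline u,z,\xi)=-\kappa_3(\partial_t-\Delta-S)\mathcal Y+o(E).
\]
Choose $\ell'$ so large that, for $\xi\ge\ell'$, the contribution of $y_0$ to $(\partial_t-\Delta-S)\mathcal Y$ is at least $-\kappa_2\vartheta E/2$, and $|\partial_1y_0|\le\kappa_2pE/8$. For $\xi\ge\ell'$, statement \eqref{comb} then gives $(\partial_t-\Delta-S)\mathcal Y\ge\kappa_2\vartheta E/2$. For $\xi\le\ell'$ we have $|S-G_u(\varphi,z_0)|\le C\kappa_3+o(1)$, so the same bound holds if $\kappa_3$ is small. This proves the first inequality in \eqref{subsup}.

On $\partial\Pi$, \eqref{pulse} and \eqref{Ebd} give
\[
\partial_1\underline u\le-p\varphi'+\kappa_3|\partial_1y_0|-\kappa_3\kappa_2pE/4+o(E).
\]
For $\xi\le\ell'$ and small $\kappa_3$ we have $\kappa_3|\partial_1y_0|\le p\varphi'$. Hence $\partial_1\underline u\le0$ on all of $\partial\Pi$. Finally, $\underline u\ge u_2$ on $\{\xi=\ell\}$ for small $\kappa_3$, because $\varphi(\ell)>3/4$.

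\section{Construction of a super-solution}\label{ApD}
Here $C$ is independent of $\gamma$, while $C_\gamma$ and the terms $o(1)$ may depend on it. Put
\[
n(x_1)=|\nabla\xi^+|=\big(a^2+p^2(1-\tfrac32\varpi)^2\big)^{1/2},\qquad\Xi=\xi^+/n,\qquad\psi=\varphi(\Xi)-\varphi(\xi),
\]
and
\[
\overline u=\phi+\psi+\kappa_1hE .
\]
The rescaling by $n$ is the device of \cite{NT}. We have $a\le n\le1$, $\varpi/C\le1-n\le C\varpi$, and $|n'|+|n''|\le C\gamma\varpi$. Therefore
\[
\big||\nabla\Xi|^2-1\big|+|\Delta\Xi|\le C\gamma\varpi(1+\Xi^2),\qquad(1+\Xi^2)\varphi'(\Xi)\le Ce^{\xi^+},
\]
and
\[
|\psi|+|\varphi'(\Xi)/n-\varphi'(\xi)|\le C_\gamma\varpi\min(1,e^\xi).
\]
It follows that
\begin{equation}\label{D1}
\begin{split}
(\partial_t-\Delta)(\phi+\psi)\ge{}&G(\phi,\zeta)+G(\varphi(\Xi),z_0)-G(\varphi(\xi),z_0)\\
&+c_0(1/n-1)\varphi'(\Xi)-C\gamma E-o(E).
\end{split}
\end{equation}
Choose $\kappa_1\in(0,1)$, independently of $\gamma$, so that $c_0(1/n-1)\varphi'(\Xi)\ge2\kappa_1E$ for $|\xi^+|\le\ell$. Then choose $\ell'\ge\ell$, depending on $\gamma$, so that $|\psi|\le\gamma E$ for $\xi^+\ge\ell'$. Let $\mathcal R=\overline u_t-\Delta\overline u-g(\overline u,z,\xi)$.

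Let $\xi^+\le\ell'$. Here $\chi=0$, and $\Phi-(\varphi,z_0)\to0$ uniformly. So the first three terms on the right of \eqref{D1} add up to $G(\phi+\psi,\zeta)+o(E)$. Let $S$ be the difference quotient of $G(\cdot,\zeta)$ between $\phi+\psi=\varphi(\Xi)+o(1)$ and $\overline u$. Then
\[
\mathcal R\ge c_0(1/n-1)\varphi'(\Xi)+\kappa_1(\partial_t-\Delta-S)(hE)-C\gamma E-o(E).
\]
For $|\xi^+|\ge\ell$ we have $S\le0$, by \eqref{Gu} and the choice of $\ell$. For $|\xi^+|\le\ell$ we have $S\le1$. In both cases, Lemma \ref{barrier} and the choice of $\kappa_1$ give
\begin{equation}\label{D2}
\mathcal R\ge(\kappa_1\vartheta-C\gamma-o(1))E .
\end{equation}

Let $\xi^+\ge\ell'$. Enlarging $\ell'$, we may assume that $\xi\ge\ell$ here. All terms involving $\psi$ are $O(\gamma E)$. So \eqref{D2} follows from \eqref{comb}, applied to the difference quotient between $\phi$ and $\phi+\kappa_1hE$.

On $\partial\Pi$ we have $\partial_1\Xi\ge-C\gamma|\Xi|$. By \eqref{pulse} and \eqref{Ebd},
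\[
\partial_1\overline u=-p(\phi'-\varphi'(\xi))+\varphi'(\Xi)\partial_1\Xi+\kappa_1\partial_1(hE)\ge(\kappa_1p/4-C\gamma-o(1))E .
\]
Finally, $\Xi<\xi$ is possible only when $\xi^+\le-1/(C\gamma)$. In that case
\[
-\psi\le\varphi(\xi^+)-\varphi(\Xi)\le C\varpi|\xi^+|e^{c_0\xi^+}\le C\gamma E .
\]
We now fix $\gamma$ so small that $5\gamma<\vartheta/2$, that all the terms $C\gamma$ above are less than $\kappa_1\min(\vartheta,p)/8$, and that the smallness conditions of Section \ref{S2} and Appendix \ref{ApC} hold. For small $\eps$, we obtain the second inequality in \eqref{subsup}, the boundary inequality $\partial_1\overline u\ge0$, and $\phi\le\overline u\le\phi+C_\gamma E$.

\begin{thebibliography}{99}\small
\bibitem{AW} D.~G. Aronson and H.~F. Weinberger, \emph{Multidimensional nonlinear diffusion arising in population genetics}, Adv. Math., 30 (1978), pp.~33--76.
\bibitem{BJSW} M. Beck, C.~K.~R.~T. Jones, D. Schaeffer, and M. Wechselberger, \emph{Electrical waves in a one-dimensional model of cardiac tissue}, SIAM J. Appl. Dyn. Syst., 7 (2008), pp.~1558--1581.
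\bibitem{BH} H. Berestycki and F. Hamel, \emph{Generalized transition waves and their properties}, Comm. Pure Appl. Math., 65 (2012), pp.~592--648.
\bibitem{Be} A.~J. Bernoff, \emph{Spiral wave solutions for reaction-diffusion equations in a fast reaction/slow diffusion limit}, Phys. D, 53 (1991), pp.~125--150.
\bibitem{CJ} P. Cornwell and C.~K.~R.~T. Jones, \emph{On the existence and stability of fast traveling waves in a doubly diffusive FitzHugh--Nagumo system}, SIAM J. Appl. Dyn. Syst., 17 (2018), pp.~754--787.
\bibitem{FN} R.~J. Field and R.~M. Noyes, \emph{Oscillations in chemical systems. IV}, J. Chem. Phys., 60 (1974), pp.~1877--1884.
\bibitem{FT} R.~J. Field and W.~C. Troy, \emph{The existence of solitary travelling wave solutions of a model of the Belousov--Zhabotinskii reaction}, SIAM J. Appl. Math., 37 (1979), pp.~561--587.
\bibitem{FM} P.~C. Fife and J.~B. McLeod, \emph{The approach of solutions of nonlinear diffusion equations to travelling front solutions}, Arch. Ration. Mech. Anal., 65 (1977), pp.~335--361.
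\bibitem{HS} M. Haragus and A. Scheel, \emph{Corner defects in almost planar interface propagation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 23 (2006), pp.~283--329.
\bibitem{HKNT} K. Has\'ik, J. Kopfov\'a, P. N\'ab\v{e}lkov\'a, and S. Trofimchuk, \emph{Bistable wavefronts in the delayed Belousov--Zhabotinsky reaction}, arXiv:2305.07823.
\bibitem{He} D. Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.
\bibitem{Ka} Ya.~I. Kanel, \emph{Existence of a traveling-wave solution of the Belousov--Zhabotinskii system}, Differ. Uravn., 26 (1990), pp.~652--660.
\bibitem{KT} J.~P. Keener and J.~J. Tyson, \emph{Spiral waves in the Belousov--Zhabotinskii reaction}, Phys. D, 21 (1986), pp.~307--324.
\bibitem{KH} N. Kopell and L.~N. Howard, \emph{Target pattern and spiral solutions to reaction-diffusion equations with more than one space dimension}, Adv. Appl. Math., 2 (1981), pp.~417--449.
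\bibitem{LS} N. Li and A. Scheel, \emph{Anchored spirals in the driven curvature flow approximation}, arXiv:2312.07809.
\bibitem{Mur} J.~D. Murray, \emph{On travelling wave solutions in a model for the Belousov--Zhabotinskii reaction}, J. Theoret. Biol., 56 (1976), pp.~329--353.
\bibitem{NT} H. Ninomiya and M. Taniguchi, \emph{Existence and global stability of traveling curved fronts in the Allen--Cahn equations}, J. Differential Equations, 213 (2005), pp.~204--233.
\bibitem{NWB} H.-T. Niu, Z.-C. Wang, and Z.-H. Bu, \emph{Curved fronts in the Belousov--Zhabotinskii reaction-diffusion systems in $\R^2$}, J. Differential Equations, 264 (2018), pp.~5758--5801.
\bibitem{ON} T. Ogiwara and K.-I. Nakamura, \emph{Spiral traveling wave solutions of nonlinear diffusion equations related to a model of spiral crystal growth}, Publ. Res. Inst. Math. Sci., 39 (2003), pp.~767--783.
\bibitem{SS} B. Sandstede and A. Scheel, \emph{Spiral waves: linear and nonlinear theory}, Mem. Amer. Math. Soc., 285 (2023); arXiv:2002.10352.
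\bibitem{Sch} A. Scheel, \emph{Bifurcation to spiral waves in reaction-diffusion systems}, SIAM J. Math. Anal., 29 (1998), pp.~1399--1418.
\bibitem{TF} J.~J. Tyson and P.~C. Fife, \emph{Target patterns in a realistic model of the Belousov--Zhabotinskii reaction}, J. Chem. Phys., 73 (1980), pp.~2224--2237.
\bibitem{WR} N. Wiener and A. Rosenblueth, \emph{The mathematical formulation of the problem of conduction of impulses in a network of connected excitable elements, specifically in cardiac muscle}, Arch. Inst. Cardiol. M\'ex., 16 (1946), pp.~205--265.
\end{thebibliography}

\end{document}
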